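\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\unif}{\mathbb P_{\mathrm{unif}}}
\newcommand{\HH}{\mathbb H}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\B}{\mathbf B}
\newcommand{\bb}{\mathbf b}
\newcommand{\uc}{\mathrm{UC}_1}
\newcommand{\lc}{\mathrm{LC}_1}
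\newcommand{\rd}{\mathrm d}
\newcommand{\ri}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}

\title{A local limit theorem for periodic TASEP at all densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the periodic totally asymmetric simple exclusion process (PTASEP) on its relaxation time scale, assuming only that the numbers of particles and holes per period tend to infinity. We find the asymptotics of the individual transition probabilities, uniformly over all initial and final configurations. The limit is a single contour integral of a Fredholm series, and it is the transition density of the periodic KPZ fixed point. This strengthens the convergence theorem of Baik, Liao and Liu to a local limit theorem and extends it to the optimal range of densities.

It follows that the spatial increments of the periodic KPZ fixed point have a density with respect to the Brownian bridge which is bounded above and below, uniformly in the initial condition. We also obtain the limit profile of TASEP on the ring in total variation, in every $L^r$ distance and in separation, and we prove the conjectured small-period limit.
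\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Growth models in the Kardar--Parisi--Zhang (KPZ) class develop correlations over distances of order $t^{2/3}$ by time $t$. On the line, their expected scaling limit is the KPZ fixed point~\cite{MQR}. On a ring of length $L$, the correlations reach the size of the system when $t$ is of order $L^{3/2}$, and a different limit appears on this relaxation time scale.

The best understood model on a ring is the PTASEP. Following work in physics~\cite{GS,DL}, and in parallel with Prolhac~\cite{Pro}, Baik and Liu found its limiting one-point distributions for special initial conditions~\cite{BL18}, and later the multipoint ones~\cite{BL19,BL21}. Baik, Liao and Liu~\cite{BLL} proved convergence of the finite-dimensional distributions for all upper semicontinuous initial conditions, and used the limit to define the periodic KPZ fixed point. Aggarwal, Corwin and Schmid~\cite{ACS} then constructed the periodic directed landscape and proved weak convergence of periodic ASEP and of periodic exponential last passage percolation. In all of these limit theorems the number of particles is proportional to $L$, and the convergence is in distribution.

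In this paper we improve the main theorem of~\cite{BLL} in both respects. We find the asymptotics of the probability of each single configuration, and we allow the density to tend to $0$ or $1$ at any speed, provided that the numbers of particles and holes diverge.

\subsection{Local limit theorem for PTASEP}

For integers $1\le N<L$, set
\[
 p:=\frac NL,\qquad q:=1-p,\qquad \sigma:=\sqrt{Lpq},\qquad t_*:=\frac{L^2}{\sigma}=\frac{L^{3/2}}{\sqrt{pq}}.
\]
We have $\frac12\min(N,L-N)\le\sigma^2\le\min(N,L-N)$. Limits ``as $\sigma\to\infty$'' are taken along an arbitrary sequence of pairs $(N,L)$ with $\min(N,L-N)\to\infty$.

\begin{defn}
Let $\HH$ be the set of $h:\Z\to\Z$ with $h(x)-h(x-1)\in\{0,1\}$ and $h(x+L)=h(x)+N$. The particles of $h$ are at $y_j:=\min\{x:h(x)\ge j\}$, $j\in\Z$. In the PTASEP $(h_t)_{t\ge0}$, each of $y_1,\dots,y_N$ jumps one step to the right at rate one, together with its translates by $L\Z$, if the target is empty. The jump lowers $h$ by one on $y_j+L\Z$. We write
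\[
 P_t(h,g):=\prob(h_t=g\mid h_0=h),\qquad \bar P_t(h,g):=\sum_{k\in\Z}P_t(h,g+k).
\]
\end{defn}

Thus $\bar P_t$ is the transition matrix of TASEP on the ring $\Z/L\Z$. Its stationary law $\unif$ is uniform on the $\binom LN$ configurations. We extend $h$ to $\R$ by linear interpolation and define
\[
 [h]_t(\alpha):=\frac{h(x)-px+pqt}{\sigma}\bigg|_{x=\alpha L+(q-p)t},
 \qquad \beta_t(h,g):=\min[g]_t-\max[h]_0 .
\]
The corner growth height of~\cite{BLL} is $x-2h_t(x)$, and $[h_t]_t$ is the rescaled height in \cite[Theorem~1.4]{BLL}.

Let $\uc$ be the set of one-periodic upper semicontinuous functions $\h:\R\to[-\infty,\infty)$ other than the constant $-\infty$. Convergence $\h_n\to\h$ in $\uc$ means that $\limsup\h_n(\alpha_n)\le\h(\alpha)$ whenever $\alpha_n\to\alpha$, and that every $\alpha$ admits a sequence $\alpha_n\to\alpha$ with $\h_n(\alpha_n)\to\h(\alpha)$. The maximum is continuous on $\uc$, and the sets $\{|\max\h|\le R\}$ are compact. Put $\lc:=-\uc$, with the corresponding topology.

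\begin{thm}[Height-function version]\label{thm:main}
The function $\cP_\tau(\h,\g)$ of Definition~\ref{def:P} is nonnegative and jointly continuous on $(0,\infty)\times\uc\times\lc$. Let $0<\tau_-<\tau_+$. There are $C,c>0$ such that $\cP_\tau(\h,\g)\le Ce^{-c|\min\g-\max\h|}$ for $\tau\in[\tau_-,\tau_+]$ and, as $\sigma\to\infty$,
\begin{equation}\label{eq:main}
 \sigma\binom LN P_t(h,g)=\cP_\tau\bigl([h]_{t_0},[g]_{t_0+t}\bigr)+o(1)\,e^{-c|\beta_t(h,g)|},\qquad t=\tau t_*,
\end{equation}
uniformly in $h,g\in\HH$, $t_0\ge0$ and $\tau\in[\tau_-,\tau_+]$.
\end{thm}

On the ring the error is small even in the relative sense. Define
\[
 \cK_\tau(\h,\g):=\int_\R\cP_\tau(\h,\g+\beta)\,\rd\beta .
\]

\begin{thm}[Ring version]\label{thm:ring}
Let $\tau_->0$. There are $C,c>0$ such that $c\le\cK_\tau\le C$ and $|\cK_\tau-1|\le Ce^{-c\tau}$ on $\uc\times\lc$ for all $\tau\ge\tau_-$. As $\sigma\to\infty$,
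\[
 \bar P_t(h,g)=(1+o(1))\binom LN^{-1}\cK_\tau\bigl([h]_0,[g]_t\bigr),\qquad t=\tau t_*,
\]
uniformly in $h,g\in\HH$ and $\tau\ge\tau_-$.
\end{thm}

Schmid and Sly~\cite{SS} proved that the total variation mixing time of TASEP on the ring has order $t_*$ and that there is no cutoff. Theorem~\ref{thm:ring} identifies the limit of the distance to equilibrium, also in stronger metrics. Let $\bb$ be a standard Brownian bridge on $[0,1]$, extended periodically.

\begin{cor}[Limit profiles]\label{cor:profile}
For $\tau>0$ and $1\le r\le\infty$, as $\sigma\to\infty$,
\[
 \max_h\Bigl\|\binom LN\bar P_{\tau t_*}(h,\cdot)-1\Bigr\|_{L^r(\unif)}\longrightarrow\max_{\h\in\uc}\bigl\|\cK_\tau(\h,\bb)-1\bigr\|_{L^r},
\]
and the separation distance $1-\binom LN\min_{h,g}\bar P_{\tau t_*}(h,g)$ converges to $1-\min\cK_\tau$.
\end{cor}

\subsection{Periodic KPZ fixed point}

We denote the periodic KPZ fixed point by $\cH(\alpha,\tau;\h)$. By \cite[Theorems~1.4 and~1.5]{BLL}, its finite-dimensional distribution functions are continuous, and they are the limits of those of $[h_{\tau t_*}]_{\tau t_*}(\alpha)$ when $[h_0]_0\to\h$ in $\uc$ and $p$ stays in a compact subset of $(0,1)$. Let $\nu$ be the measure on $C(\R/\Z)$ given by $\int F\,\rd\nu=\int_\R\E F(\bb+\beta)\,\rd\beta$.

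\begin{thm}\label{thm:PKPZ}
Let $\h\in\uc$ and $0=\tau_0<\tau_1<\dots<\tau_m$.
\begin{enumerate}[(a)]
\item (Transition density) The functions $\cH(\cdot,\tau_i;\h)$, $1\le i\le m$, have continuous versions, whose joint density with respect to $\nu^{\otimes m}$ is $\prod_{i=1}^m\cP_{\tau_i-\tau_{i-1}}(\g_{i-1},\g_i)$, where $\g_0:=\h$.
\item (All densities) If $\sigma\to\infty$ and $[h_0]_0\to\h$ in $\uc$, then $([h_{\tau_it_*}]_{\tau_it_*})_{i=1}^m$ converges in law to $(\cH(\cdot,\tau_i;\h))_{i=1}^m$ in $C(\R/\Z)^m$.
\item (Optimality) If $\sigma$ stays bounded, then even the finite-dimensional distributions fail to converge to those of $\cH$.
\end{enumerate}
\end{thm}

In particular, $\cH(\cdot,\tau;\h)-\cH(0,\tau;\h)$ has density $\cK_\tau(\h,\cdot)$ with respect to the Brownian bridge, and this density lies between two positive constants that depend only on $\tau$. For comparison, the increments of the KPZ fixed point on the line are locally absolutely continuous with respect to Brownian motion~\cite{SV}, and mutual absolute continuity is the subject of~\cite{TS}.

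\begin{thm}[Small-period limit]\label{thm:small}
Let $\B$ be a standard Brownian motion. For every family $\h_\lambda\in\uc$, as $\lambda\to\infty$,
\[
 \frac{\sqrt2}{\pi^{1/4}\sqrt\lambda}\bigl(\cH(\cdot,\lambda\tau;\h_\lambda)-\max\h_\lambda+\lambda\tau\bigr)\longrightarrow\B(\tau)
\]
in law in $C(\R/\Z)$, jointly for any finite set of times $\tau>0$.
\end{thm}

For the period $\lambda^{-2/3}$, this proves \cite[Conjecture~1.6(b)]{BLL}. Its one-point case is \cite[Proposition~1.7]{BLL}, and part (a) of the conjecture was proved in~\cite{ACS}. We do not treat ASEP, tightness in the time variable, or the coupling of several initial conditions; for densities bounded away from $0$ and $1$ we refer to~\cite{ACS}.

\subsection{Proof strategy and organization of the paper}

Section~\ref{sec:formula} defines $\cP_\tau$. In Section~\ref{sec:exact} we start from the transition probability of~\cite{BL18} and express its dependence on both configurations through a Bernoulli random walk. One ingredient is a version of the characteristic function of~\cite{BLL}, and the idea of representing it by two hitting times is theirs. The other is a new formula for the energy function, which we derive from the random walk loop measure. It replaces the Fredholm determinant of \cite[Theorem~5.8]{BLL} by a series of expected maxima.

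Section~\ref{sec:asym} analyzes the formula uniformly in the density. The resulting bounds deteriorate as $\beta_t(h,g)\to-\infty$. We overcome this in Section~\ref{sec:uniform} by an induction on time scales, which balances the growth of these bounds against a lower tail estimate for last passage percolation. Sections~\ref{sec:pfmain}--\ref{sec:pfPKPZ} complete the proofs.

The letters $C,c$ denote positive constants that do not depend on $N$, $L$ or the configurations. For a function $f$ we write $\check f(x):=-f(-x)$.

\section{Transition density formula for the periodic KPZ fixed point}\label{sec:formula}

Let $\bb_n$ be a standard Brownian bridge on $[0,n]$. As in~\cite{BLL}, set $A_1(z):=-\mathrm{Li}_{3/2}(z)/\sqrt{2\pi}$ and $A_2(z):=-\mathrm{Li}_{5/2}(z)/\sqrt{2\pi}$. For $0<|z|<1$, let $\mathrm L_z$ and $\mathrm R_z$ be the sets of solutions of $e^{-\xi^2/2}=z$ with negative and positive real part, respectively.

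\begin{defn}
For $\h\in\uc$ and $|z|<1$, define
\[
 \Phi_\h(z):=\frac1{\sqrt{2\pi}}\sum_{n\ge1}\frac{z^n}{n^{3/2}}\,\E\max_{0\le\alpha\le n}\bigl(\h(\alpha)-\bb_n(\alpha)\bigr).
\]
Let $\cT_a:=\inf\{\alpha\ge a:\B(\alpha)\le\h(\alpha)\}$ and $M_\eta(\alpha):=e^{\eta\B(\alpha)-\eta^2\alpha/2}$. For $\xi\in\mathrm L_z$ and $\eta\in\mathrm R_z$, define
\begin{equation}\label{eq:Xlim}
 \cX_\h(\xi,\eta):=\int_\R e^{-\xi y+a\xi^2/2}\,\E_{\B(a)=y}\bigl[M_\eta(\cT_a)-M_\eta(\cT_{a+1})\bigr]\,\rd y .
\end{equation}
\end{defn}

By \cite[Lemma~3.5]{BLL}, the integral \eqref{eq:Xlim} converges absolutely and does not depend on $a\in\R$. It is the periodic characteristic function of $\h(-\,\cdot)$ in the sense of that paper. The bridge maxima in $\Phi_\h$ also occur in the proof of \cite[Corollary~3.2]{BLL}, and related maxima arise in the late-time expansions of Mallick and Prolhac~\cite{MP}.

\begin{defn}\label{def:P}
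For $\tau>0$, $\h\in\uc$ and $\g\in\lc$, define
\[
 \cP_\tau(\h,\g):=-\frac1{\sqrt{2\pi}}\oint_{|z|=1/e}e^{\Phi_\h(z)+\Phi_{\check\g}(z)+\tau A_2(z)}\,\mathrm D(z)\,\frac{\rd z}{2\pi\ri},
\]
where
\begin{equation}\label{eq:Dlim}
 \mathrm D(z):=\sum_{I,J}\det[\cX_\h]_{I\times J}\,\det[\cX_{\check\g}]_{I\times J}\prod_{\xi\in I}\frac{e^{-\tau\xi^3/3}}{\xi}\prod_{\eta\in J}\frac{e^{\tau\eta^3/3}}{\eta}.
\end{equation}
The sum is over finite sets $I\subset\mathrm L_z$ and $J\subset\mathrm R_z$ of equal size, and the empty sets contribute $1$.
\end{defn}

The convergence of the series is part of Proposition~\ref{prop:conv}.

\section{Probabilistic representation of the PTASEP transition probability}\label{sec:exact}

\subsection{Bethe roots and the Bernoulli walk}

Let $S$ be the walk whose steps equal $1$ with probability $p$ and $0$ with probability $q$. Under $\prob_{x,i}$ it starts from $S_x=i$, and $\prob:=\prob_{0,0}$. Set
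\begin{gather*}
 \phi(\zeta):=q+p\zeta,\qquad \chi(\zeta):=\frac{\phi(\zeta)^L}{\zeta^N}=\E\,\zeta^{S_L-N},\qquad
 D(\zeta):=\frac{\zeta\chi'(\zeta)}{\chi(\zeta)}=\frac{\sigma^2(\zeta-1)}{\phi(\zeta)},\\
 w(\zeta):=-\frac{p\zeta}{\phi(\zeta)},\qquad \psi_\zeta(x,i):=\zeta^i\phi(\zeta)^{-x}.
\end{gather*}
Let $0<|z|<1$. The \emph{Bethe roots} are the $L$ solutions of $z\chi(\zeta)=1$. By Rouch\'e's theorem, $N$ of them lie inside the unit circle and $L-N$ lie outside; we call these sets $\cI$ and $\cO$. The roots are simple, because $D$ vanishes only at $1$. For a Bethe root $\zeta$, the process $\psi_\zeta(x,S_x)$ is a martingale, and
\begin{equation}\label{eq:psi}
 \psi_\zeta(x+L,i+N)=z\psi_\zeta(x,i),\qquad |\psi_\zeta(x,i)|=|\zeta|^{i-px}|z|^{x/L}.
\end{equation}

Let $y_j$ and $x_j$ be the particles of $h$ and $g$. Proposition~5.1 of~\cite{BL18} states that
\[
 P_t(h,g)=\oint\det\Biggl[\sum_{w:\,w^N(w+1)^{L-N}=Z}\frac{w^{j-i+1}(w+1)^{y_j-x_i+i-j}e^{tw}}{Lw+N}\Biggr]_{i,j=1}^N\frac{\rd Z}{2\pi\ri Z},
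\]
where the contour is a circle about the origin and $Z$ is the $L$th power of the variable used there. Substitute $w=w(\zeta)$ and $Z=(-p)^Nq^{L-N}z$. Since $w+1=q/\phi$ and $Lw+N=-D$, removing the conjugating factors $(-p/q)^{j-i}$ gives
\begin{equation}\label{eq:BL}
 P_t(h,g)=q^{\sum_{j=1}^N(y_j-x_j)}\oint\det\Biggl[p\sum_{\zeta\in\cI\cup\cO}\frac{\psi_\zeta(y_j,j)\psi_\zeta(1-x_i,1-i)}{D(\zeta)}e^{tw(\zeta)}\Biggr]_{i,j=1}^N\frac{\rd z}{2\pi\ri z}.
\end{equation}
Note that $\check g\in\HH$, and that its particle with label $1-i$ is at $1-x_i$.

\begin{defn}
Let $\pi_n:=\prob(S_{nL}=nN)$ and $m_n(h):=\E[\max_{0\le x\le nL}(h(x)-S_x)\mid S_{nL}=nN]$. For $|z|<1$, set
\[
 \Pi(z):=\sum_{n\ge1}\frac{\pi_nz^n}{n},\qquad E(z):=-pq\sum_{n\ge1}\frac{\pi_nz^n}{n-1/L},\qquad \Phi_h(z):=\sum_{n\ge1}\frac{\pi_nz^n}{n}\,m_n(h).
\]
Let $T_a:=\min\{x\ge a:S_x\le h(x)\}$. For $\zeta\in\cI$ and $\omega\in\cO$, set
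\begin{equation}\label{eq:X}
 X_h(\zeta,\omega):=\sum_{i\in\Z}\psi_\zeta(a,i)^{-1}\,\E_{a,i}\bigl[\psi_\omega(T_a,S_{T_a})-\psi_\omega(T_{a+L},S_{T_{a+L}})\bigr],\qquad a=0.
\end{equation}
\end{defn}

The times $T_a$ are finite because $S_x-px$ is recurrent. The sum \eqref{eq:X} has finitely many nonzero terms: for large $i$ we have $T_0=T_L$, while for very negative $i$ we have $T_0=0$ and $T_L=L$, and the martingale property applies.

\begin{thm}\label{thm:exact}
For $h,g\in\HH$ and $t\ge0$,
\begin{equation}\label{eq:exact}
 \binom LNP_t(h,g)=-\pi_1\oint_{|z|=1/e}e^{\Phi_h(z)+\Phi_{\check g}(z)+\Pi(z)+tE(z)}\sum_{I,J}\Theta_{I,J}\,\frac{\rd z}{2\pi\ri},
\end{equation}
where the sum is over $I\subset\cI$ and $J\subset\cO$ with $|I|=|J|$, and
\[
 \Theta_{I,J}:=\det[X_h]_{I\times J}\,\det[X_{\check g}]_{I\times J}\prod_{\zeta\in I}\frac{e^{-tw(\zeta)}}{D(\zeta)}\prod_{\omega\in J}\frac{e^{tw(\omega)}}{D(\omega)}.
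\]
Moreover, if $h_0=h$, then $\E\,e^{\Phi_{h_t}(z)}=e^{\Phi_h(z)+tE(z)}$ for $|z|<1$.
\end{thm}

\subsection{The characteristic function}

We say that $(x,i)$ is \emph{above} $h$ if $i>h(x)$. The walk can leave the region above $h$ only along an edge $(y_j-1,j)\to(y_j,j)$. Let $A_h:=[\psi_\zeta(y_j,j)]_{1\le j\le N,\,\zeta\in\cI}$. The next lemma is the Bernoulli analogue of \cite[Theorem~5.6]{BLL}, with a different proof.

\begin{lm}\label{lm:X}
The matrix $A_h$ is invertible, and for $\omega\in\cO$ and $j\in\Z$,
\begin{equation}\label{eq:reflect}
 \psi_\omega(y_j,j)=-\sum_{\zeta\in\cI}\frac{X_h(\zeta,\omega)}{D(\zeta)}\psi_\zeta(y_j,j).
\end{equation}
\end{lm}

\begin{proof}
Let $u=\sum_{\zeta\in\cI}c_\zeta\psi_\zeta$. If the walk starts above $h$, then by \eqref{eq:psi} the martingale $u(x,S_x)$ is bounded up to the hitting time. Hence
\begin{equation}\label{eq:OST}
 u(x,i)=\E_{x,i}\,u(T_x,S_{T_x})\qquad\text{for $(x,i)$ above $h$.}
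\end{equation}
Suppose that $u(y_j,j)=0$ for $1\le j\le N$. By \eqref{eq:psi} this holds for all $j$. Thus $\sum c_\zeta\zeta^i=0$ for all large $i$, and all $c_\zeta$ vanish. So $A_h$ is invertible.

Now choose the $c_\zeta$ so that $u(y_j,j)=\psi_\omega(y_j,j)$ for all $j$, and put $U_i:=\E_{0,i}\psi_\omega(T_0,S_{T_0})$. Then $U_i=\sum c_\zeta\zeta^i$ for $i>h(0)$ by \eqref{eq:OST}, and $U_i=\omega^i$ for $i\le h(0)$. By the Markov property and \eqref{eq:psi}, the expectation in \eqref{eq:X} equals $V_i:=U_i-z\E\,U_{i+S_L-N}$. For $|v|=1$, therefore,
\[
 \sum_iv^{-i}V_i=(1-z\chi(v))\sum_iv^{-i}U_i=(1-z\chi(v))\Bigl(\sum_{\zeta\in\cI}\frac{c_\zeta v}{v-\zeta}+\frac v{\omega-v}+R(v)\Bigr),
\]
where $R$ is a Laurent polynomial. The first and last expressions are rational in $v$. Letting $v\to\zeta$ gives $X_h(\zeta,\omega)=-z\zeta\chi'(\zeta)c_\zeta=-D(\zeta)c_\zeta$.
\end{proof}

If $h'(x)=h(x-a)+b$ with $a,b\in\Z$, then
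\begin{equation}\label{eq:shift}
 X_{h'}(\zeta,\omega)=\frac{\psi_\omega(a,b)}{\psi_\zeta(a,b)}X_h(\zeta,\omega),\qquad \Phi_{h'}=\Phi_h+(b-pa)\Pi .
\end{equation}
The first identity holds because \eqref{eq:reflect} determines $X_h$. It shows that \eqref{eq:X} is valid for every $a\in\Z$. The second holds because the steps of the conditioned walk are exchangeable and have mean $p$.

\subsection{The energy function and the loop measure}

We recall a standard identity; see~\cite{LeJan}. Consider a transient sub-Markov chain with Green function $G$. Its loop measure $\mathfrak m$ gives to each closed path its probability divided by its number of steps. For a finite set $A$ of states,
\begin{equation}\label{eq:loop}
 \det[G]_{A\times A}=\exp\mathfrak m(\text{the loop meets }A).
\end{equation}
Indeed, if $f$ is the return probability of a state $v$, then $G(v,v)=1/(1-f)$, and the loops that visit $v$ exactly $k$ times have mass $f^k/k$. The general case follows by taking Schur complements, which amounts to killing the chain at the points of $A$ one after another.

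For $0<z<1$, we apply this to the walk $(x,S_x)$ on the cylinder $\Z^2/(L,N)\Z$, killed at each step with probability $1-z^{1/L}$. A loop of length $nL$ crosses the column $x=0$ exactly $n$ times. So for an event $F$ that does not depend on the starting point of the loop,
\begin{equation}\label{eq:loop2}
 \mathfrak m(F)=\sum_{n\ge1}\frac{\pi_nz^n}{n}\,\E\bigl[\#\{i\in\Z:i+S\in F\}\bigm|S_{nL}=nN\bigr].
\end{equation}

\begin{lm}\label{lm:energy}
The quantity $q^{y_1+\dots+y_N}e^{-\Phi_h(z)}\det A_h$ does not depend on $h\in\HH$.
\end{lm}

\begin{proof}
Any two elements of $\HH$ are connected by jumps and reversed jumps. So it suffices to compare $h$ with the function $h'$ produced by a jump $y_j\to y_j+1$. The ratio $\det A_h/\det A_{h'}$ is symmetric in the roots in $\cI$, hence analytic in $0<|z|<1$, and we may take $0<z<1$.

The two matrices differ only in row $j$. Thus the ratio equals $u(v)$, where $v=(y_j,j)$ and $u$ is the combination of the $\psi_\zeta$, $\zeta\in\cI$, with $u(y'_k,k)=\delta_{jk}$ for $1\le k\le N$. The point $v$ is above $h'$. A walk above $h'$ can enter $(y_j+1,j)$ only from $v$, by a step of probability $q$. Therefore \eqref{eq:OST} and \eqref{eq:psi} give $u(v)=qG'(v,v)$, where $G'$ is the Green function of the chain on the cylinder restricted to the region above $h'$.

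By \eqref{eq:loop}, $\log G'(v,v)$ is the mass of the loops that stay above $h'$ but do not stay above $h$. The loop $i+S$ has this property if and only if $\max(h'-S)<i\le\max(h-S)$. By \eqref{eq:loop2}, the mass is $\Phi_h(z)-\Phi_{h'}(z)$.
\end{proof}

\begin{lm}\label{lm:norm}
We have
\[
 \Delta(h,g):=q^{\sum_{j=1}^N(y_j-x_j)}\det\Biggl[p\sum_{\zeta\in\cI}\frac{\psi_\zeta(y_j,j)\psi_\zeta(1-x_i,1-i)}{D(\zeta)}\Biggr]_{i,j=1}^N=-zp^Nq^{L-N}e^{\Phi_h+\Phi_{\check g}+\Pi}.
\]
\end{lm}

\begin{proof}
The determinant equals $\det A_h\det A_{\check g}$ times a factor independent of $h$ and $g$. By Lemma~\ref{lm:energy}, it is enough to treat $g=h+1$, and we may again take $0<z<1$. Then $x_i=y_{i-1}$. Moving the first row to the end and using \eqref{eq:psi}, we get
\[
 \Delta(h,h+1)=(-1)^{N-1}zq^L\det[pW_{jk}]_{j,k=1}^N,\qquad W_{jk}:=\sum_{\zeta\in\cI}\frac{\psi_\zeta(y_j-y_k+1,j-k)}{D(\zeta)}.
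\]
Let $G_{jk}:=\sum_{n\in\Z}z^n\,\prob_{y_j,j}(\text{the walk visits }(y_k-1+nL,k+nN))$. For $j<k\le j+N$ only $n\ge0$ contributes, and the residue theorem gives
\[
 G_{jk}=\oint_{|v|=1}\frac{\psi_v(y_j-y_k+1,j-k)}{1-z\chi(v)}\frac{\rd v}{2\pi\ri v}=-W_{jk}-\frac{\mathbf 1_{k=j+N}}{zq},
\]
the last term being the residue at $0$. Replacing $k$ by $k-N$ multiplies both $G_{jk}$ and $W_{jk}$ by $z$. Hence $-qW_{jk}=\delta_{jk}+qG_{jk}$ for $1\le j,k\le N$, and
\[
 \Delta(h,h+1)=-zp^Nq^{L-N}\det[\delta_{jk}+qG_{jk}]_{j,k=1}^N .
\]
Insert a new state in the middle of each edge $(y_k-1,k)\to(y_k,k)$. This does not change the mass of any unrooted loop. The Green function between the new states is $\delta_{jk}+qz^{(y_k-y_j)/L}G_{jk}$. By \eqref{eq:loop}, the logarithm of the last determinant is the mass of the loops that use one of these edges. The loop $i+S$ does so if and only if $\min(h-S)<i\le\max(h-S)$. By \eqref{eq:loop2} and time reversal of the conditioned walk, the mass is $\Phi_h+\Phi_{\check h}$. Finally, $\Phi_{\check h}=\Phi_{\check g}+\Pi$ by \eqref{eq:shift}.
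\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Use \eqref{eq:reflect}, for $h$ and for $\check g$, to eliminate the functions $\psi_\omega$ from \eqref{eq:BL}. By the Cauchy--Binet formula, the determinant in \eqref{eq:BL}, multiplied by the power of $q$, equals
\[
 \Delta(h,g)\,e^{t\sum_{\zeta\in\cI}w(\zeta)}\sum_{I,J}\Theta_{I,J}.
\]
The function $w$ vanishes at $0$, and its pole is cancelled by a zero of $\chi'$. Using $w'=-pq/\phi^2$, we find
\[
 \sum_{\zeta\in\cI}w(\zeta)=\oint_{|v|=1}w(v)\,\frac{\rd\log(1-z\chi(v))}{2\pi\ri}=\sum_{n\ge1}\frac{z^n}n\oint_{|v|=1}w'\chi^n\frac{\rd v}{2\pi\ri}=-pq\sum_{n\ge1}\frac{z^n}n\prob(S_{nL-2}=nN-1).
\]
The last probability is $\pi_n\,nL/(nL-1)$, so the sum is $E(z)$. Lemma~\ref{lm:norm} now gives \eqref{eq:exact}.

By Lemma~\ref{lm:energy}, $e^{\Phi_h}$ is a constant multiple of $\det[w(\zeta)^j(1+w(\zeta))^{y_j-j}]_{1\le j\le N,\,\zeta\in\cI}$. The increment of this determinant under $y_j\to y_j+1$ is obtained by multiplying the entries of row $j$ by $w(\zeta)$. If the jump is blocked, the new row is proportional to the cyclically next row, and the increment is zero. The sum of the increments over all $j$ is $\sum_{\zeta\in\cI}w(\zeta)$ times the determinant. So $e^{\Phi_h}$ is an eigenfunction of the generator with eigenvalue $E(z)$. The last claim follows, because $\Phi_h$ has bounded jumps and the total jump rate is at most $N$.
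\end{proof}

\section{Asymptotic analysis at all densities}\label{sec:asym}

\subsection{Random walk estimates}

Let $\kappa(s):=\log\chi(e^{s/\sigma})$ be the cumulant generating function of $(S_L-N)/\sigma$. For real $s$ we have $\kappa''(s)=L\tilde p(1-\tilde p)/\sigma^2$ with $\tilde p=pe^{s/\sigma}/\phi(e^{s/\sigma})$. Direct computation gives
\begin{gather}
 e^{-|s|/\sigma}\le\kappa''(s)\le e^{|s|/\sigma},\qquad \kappa''=1+\frac{q-p}\sigma\kappa'-\frac{(\kappa')^2}L,\label{eq:kappa}\\
 |\chi(e^{s/\sigma+\ri\theta})|\le\exp\bigl(\kappa(s)-\sigma^2\kappa''(s)(1-\cos\theta)\bigr).\label{eq:chi}
\end{gather}
As $\sigma\to\infty$, $\kappa(s)\to s^2/2$ locally uniformly in $\mathbb C$. By Stirling's formula, $c/\sqrt n\le\sigma\pi_n\le1/\sqrt{2\pi n}$, and $\sigma\pi_n\to1/\sqrt{2\pi n}$ as $\sigma\to\infty$. Hence, uniformly in $|z|\le1/2$,
\begin{equation}\label{eq:Psi}
 |\sigma\Pi|\le1,\qquad \sigma\Pi\to-A_1,\qquad \Psi:=t_*(E+pq\Pi)=-\sum_{n\ge1}\frac{\sigma\pi_nz^n}{n(n-1/L)}\to A_2 .
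\end{equation}

As $\sigma\to\infty$, the process $(S_{\alpha L}-\alpha N)/\sigma$ converges in law to Brownian motion. Conditioned on $S_{nL}=nN$ it converges to $\bb_n$, by the invariance principle for exchangeable steps \cite[Theorem~24.1]{Bil}, since the rescaled steps are at most $1/\sigma$ in size. For $n=1$, the conditioned steps have law $\unif$.

We have $\max_k\prob(S_j=k)\le C/\sqrt{jpq}$. Thus the first $\lceil nL/2\rceil$ steps of the conditioned walk have density at most $C$ with respect to the free walk. Doob's inequality and time reversal now give
\begin{equation}\label{eq:bridge}
 \prob\Bigl(\max_{x\le nL}|S_x-px|\ge u\sigma\sqrt n\Bigm|S_{nL}=nN\Bigr)\le Ce^{-u}.
\end{equation}

\begin{lm}\label{lm:Phi}
For $|z|\le1/2$ we have $|\Phi_h(z)-\sigma\Pi(z)\max[h]_0|\le C|z|$. If $\sigma\to\infty$ and $[h]_0\to\h$ in $\uc$, then $\Phi_h(z)\to\Phi_\h(z)$.
\end{lm}

\begin{proof}
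By \eqref{eq:bridge}, $|m_n(h)/\sigma-\max[h]_0|\le C\sqrt n$. This gives the first claim and dominates the series. Couple the rescaled conditioned walks so that they converge uniformly to $\bb_n$. Then $\max(h-S)/\sigma\to\max(\h-\bb_n)$, and \eqref{eq:bridge} gives convergence of the expectations.
\end{proof}

Combined with the last claim of Theorem~\ref{thm:exact}, the lemma shows that for real $|z|\le1/2$ and $t=\tau t_*$,
\begin{equation}\label{eq:mgf}
 \Bigl|\log\E\exp\bigl(\sigma\Pi(z)(\max[h_t]_t-\max[h_0]_0)\bigr)-\tau\Psi(z)\Bigr|\le C|z|,
\end{equation}
with $C$ independent of $\tau$.

\subsection{Bounds for the series}

In the rest of this section, $|z|=1/e$ and $\sigma\ge2$. For a Bethe root $\zeta$ put $s_\zeta:=\sigma\log|\zeta|$. Since $1=\log|\chi(\zeta)|\le\kappa(s_\zeta)$, \eqref{eq:kappa} implies that $|s_\zeta|>1$. Since $|\phi(\zeta)|\le\max(1,|\zeta|)$, it follows that
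\begin{equation}\label{eq:D}
 |D(\zeta)|\ge\sigma^2(1-e^{-1/\sigma})\ge\sigma/2 .
\end{equation}

\begin{lm}\label{lm:bounds}
Let $\zeta\in\cI$, $\omega\in\cO$ and $t=\tau t_*$.
\begin{enumerate}[(a)]
\item For $u\ge1$, at most $Cu^2e^{4u/\sigma}$ Bethe roots $v$ satisfy $|s_v|\le u$.
\item $|X_h(\zeta,\omega)|\le16\sigma\exp\bigl((s_\omega-s_\zeta)\max[h]_0+\kappa(s_\zeta)\bigr)$.
\item $t\Re(w(\omega)-w(\zeta))\le(2\tau-pqt/\sigma)(s_\omega-s_\zeta)-\tau|s_\zeta|\kappa(s_\zeta)-\tau s_\omega\kappa(s_\omega)$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) Let $F(s)$ be the mean of $\log|1-z\chi|$ over the circle of radius $e^{s/\sigma}$. The function $1-z\chi$ has winding number zero on the unit circle. By Jensen's formula, the number of roots in question is at most $\frac\sigma u(F(2u)+F(-2u)-2F(0))$. We have $|F(0)|=|\Re\Pi(z)|\le1/\sigma$. By \eqref{eq:chi},
\[
 F(s)\le\int_\R\log\bigl(1+e^{\kappa(s)-c\sigma^2\kappa''(s)\theta^2}\bigr)\,\rd\theta\le\frac{C(1+\kappa(s))^{3/2}}{\sigma\sqrt{\kappa''(s)}}.
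\]
Now apply \eqref{eq:kappa}.

(b) By \eqref{eq:psi}, both values of $\psi_\omega$ in \eqref{eq:X} have modulus at most $e^{s_\omega\max[h]_0}$. They cancel unless $T_0<L$, which requires $i\le\sigma\max[h]_0+Y$ with $Y:=\max_{0\le x\le L}(px-S_x+S_0)$. Summing the geometric series over $i$ gives
\[
 |X_h(\zeta,\omega)|\le4\sigma e^{(s_\omega-s_\zeta)\max[h]_0}\,\E\,e^{|s_\zeta|Y/\sigma}.
\]
By Doob's $L^2$ inequality, the expectation is at most $4e^{\kappa(s_\zeta)}$.

(c) At a Bethe root $v$ with $s_v=s$ we have $|\phi(v)|=e^{ps/\sigma+1/L}$. Therefore
\[
 2\Re w(v)+1=|1+w(v)|^2-|w(v)|^2=e^{-2/L}\bigl(q^2e^{-2ps/\sigma}-p^2e^{2qs/\sigma}\bigr).
\]
Thus $t\Re w(v)$ is an explicit function of $s$, and its derivative is
\[
 -\frac{pqt}\sigma e^{(\kappa(2s)-2)/L}\le-\frac{pqt}\sigma-\tau(\kappa(2s)-2).
\]
Integrate from $s_\zeta$ to $s_\omega$, and use $|\int_0^s\kappa(2u)\,\rd u|\ge|s|\kappa(s)$, which holds by convexity.
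\end{proof}

\begin{prop}\label{prop:crude}
There is an absolute constant $C$ with the following property. If $1\le Q\le\sigma/15$, $Q^{-1}\le\tau\le Q$, $t=\tau t_*$ and $\beta:=\beta_t(h,g)\ge-Q$, then
\[
 \sigma\binom LNP_t(h,g)\le e^{CQ^4-|\beta|}.
\]
\end{prop}

\begin{proof}
We have $\max[h]_0+\max[\check g]_0=pqt/\sigma-\beta$. For $|I|=|J|=n$, Hadamard's inequality, \eqref{eq:D} and Lemma~\ref{lm:bounds} give
\[
 |\Theta_{I,J}|\le(32^2n)^n\prod_{v\in I\cup J}\exp\bigl((2-\tau|s_v|)\kappa(s_v)+(2\tau-\beta)|s_v|\bigr).
\]
For $|s|>1$ we have $(2\tau-\beta)|s|\le3Q|s|-\beta_+$. By \eqref{eq:kappa} and convexity, $\kappa(s)\ge|s|\min(|s|,\sigma)/6$. So for $|s|\ge15Q$,
\[
 (2-\tau|s|)\kappa(s)+3Q|s|\le-\frac{\tau|s|}2\cdot\frac{15Q|s|}6+\frac{s^2}5\le-s^2 .
\]
For $|s|\le15Q$ we use $\kappa(s)\le2s^2$. Altogether,
\begin{equation}\label{eq:term}
 |\Theta_{I,J}|\le n!\prod_{v\in I\cup J}e^{CQ^2-s_v^2-\beta_+}.
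\end{equation}
By Lemma~\ref{lm:bounds}(a), $\sum_ve^{-s_v^2/2}\le C$. Summing first over $I$, which removes the factor $n!$, and then over $J$, we get
\[
 \sum_{|I|=|J|\ge1}|\Theta_{I,J}|\le e^{-2\beta_+}\prod_{\omega\in\cO}\bigl(1+e^{C'Q^2-s_\omega^2}\bigr)\le e^{CQ^4-2\beta_+}.
\]
In the last step, the $O(Q^2)$ roots with $s_\omega^2\le2C'Q^2$ contribute $O(Q^2)$ each to the logarithm, and the other roots contribute $O(1)$ in total.

The term $I=J=\varnothing$ in \eqref{eq:exact} is analytic in the unit disc and integrates to zero. By Lemma~\ref{lm:Phi} and \eqref{eq:Psi}, the exponent in \eqref{eq:exact} equals $-\beta\sigma\Pi+\tau\Psi+O(1)$, so its modulus is at most $|\beta|+CQ$. Since $|\beta|-2\beta_+\le2Q-|\beta|$, the result follows.
\end{proof}

\subsection{Pointwise convergence}

By \eqref{eq:chi}, a Bethe root with bounded $s_\zeta$ has the form $\zeta=e^{\xi/\sigma}$ with $\xi$ bounded. The Bethe equation reads $ze^{\kappa(\xi)}=1$. By Hurwitz's theorem, these $\xi$ converge to the points of $\mathrm L_z\cup\mathrm R_z$, one root to each point. In this variable,
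\begin{equation}\label{eq:local}
 \psi_\zeta(x,i)=e^{\xi(i-px)/\sigma-\kappa(\xi)x/L},\qquad D(\zeta)=\sigma\kappa'(\xi),\qquad w(\zeta)+p=-\sigma\kappa'(\xi)/L .
\end{equation}

\begin{lm}\label{lm:Xconv}
Suppose that $\sigma\to\infty$, $[h]_0\to\h$ in $\uc$, $\sigma\log\zeta\to\xi\in\mathrm L_z$ and $\sigma\log\omega\to\eta\in\mathrm R_z$. Then $X_h(\zeta,\omega)/\sigma\to\cX_\h(\xi,\eta)$.
\end{lm}

\begin{proof}
Choose $a\in\R$ with $\h(a)=\limsup_{\alpha\downarrow a}\h(\alpha)$. Only countably many points fail this condition, since each of them is the left endpoint of a component of $\{\h<r\}$ for some rational $r$. Use \eqref{eq:X} with base point $\lfloor aL\rfloor$, and write $X_h/\sigma$ as an integral over $y$, where $i=\lfloor p\lfloor aL\rfloor+\sigma y\rfloor$. Couple the walks so that their rescaled increments converge locally uniformly to a Brownian motion $W$ with $W(a)=0$.

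Fix the path $W$ and $a'\in\{a,a+1\}$. Let $\cT(y)$ be the time $\cT_{a'}$ for the path $y+W$, and let $T(y)$ be the corresponding discrete time. The upper half of the definition of convergence in $\uc$ gives $\liminf T(y)/L\ge\cT(y)$. If $y'>y$, then $y+W<\h$ at time $\cT(y')$. If this time is $a'$, then by the choice of $a$ the strict inequality also holds at times decreasing to $a'$. In both cases, the lower half of the definition gives $\limsup T(y)/L\le\cT(y')$. Thus $T(y)/L\to\cT(y)$ at every continuity point of the monotone function $\cT$.

By \eqref{eq:local}, Fubini's theorem and bounded convergence, the integrand converges to that of \eqref{eq:Xlim} for almost every $y$. For every $\lambda>0$, Doob's inequality bounds the probability of a hit during the first period by $C_\lambda e^{-\lambda y}$. As in Lemma~\ref{lm:bounds}(b), the integrand is therefore $O(e^{-|y|})$, and dominated convergence applies.
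\end{proof}

For $g\in\HH$ and $t\ge0$, set $k:=\lfloor(q-p)t\rfloor$, $r:=\lfloor p^2t\rfloor$ and $g^\circ(x):=g(x+k)+r$. Then
\begin{equation}\label{eq:frame}
 \bigl|[g^\circ]_u-[g]_{t+u}\bigr|\le2/\sigma\quad\text{for all }u\ge0,\qquad |r+pk-pqt|\le2 .
\end{equation}

\begin{prop}\label{prop:conv}
The series \eqref{eq:Dlim} converges absolutely. The function $\cP_\tau(\h,\g)$ is nonnegative, jointly continuous, and real analytic in $\tau$. If $\sigma\to\infty$, $t/t_*\to\tau>0$, $[h]_{t_0}\to\h$ in $\uc$ and $[g]_{t_0+t}\to\g$ in $\lc$, then $\sigma\binom LNP_t(h,g)\to\cP_\tau(\h,\g)$.
\end{prop}

\begin{proof}
If $\h$ is smooth, then $x\mapsto\lfloor px+\sigma\h(x/L)\rfloor$ belongs to $\HH$ for large $\sigma$. Smooth functions are dense in $\uc$, so every $\h\in\uc$ is a limit of profiles $[h]_0$ along any sequence with $\sigma\to\infty$. Lemmas~\ref{lm:bounds}(b) and~\ref{lm:Xconv} thus give
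\[
 |\cX_\h(\xi,\eta)|\le16\exp\bigl(\Re(\eta-\xi)\max\h+(\Re\xi)^2/2\bigr).
\]
The points of $\mathrm R_z=-\mathrm L_z$ approach the directions $\pm\pi/4$. So $|e^{\tau\eta^3/3}|\le Ce^{-c|\eta|^3}$ on $\mathrm R_z$, locally uniformly in $|\arg\tau|<\pi/4$. Hadamard's inequality gives the absolute convergence and the analyticity.

We turn to the limit. By translation invariance and \eqref{eq:frame}, we may assume $t_0=0$. Let $f$ be the reflection of $g^\circ$, that is, $f(x)=-g^\circ(-x)$. Then $[f]_0\to\check\g$ in $\uc$ and $\check g(x)=f(x+k)+r$. By \eqref{eq:shift}, \eqref{eq:frame} and Lemma~\ref{lm:Phi}, the exponent in \eqref{eq:exact} is
\[
 \Phi_h+\Phi_f+\frac t{t_*}\Psi+O(1/\sigma)\longrightarrow\Phi_\h+\Phi_{\check\g}+\tau A_2 .
\]
By \eqref{eq:shift}, in $\Theta_{I,J}$ we may replace $X_{\check g}$ by $X_f$ if we also replace $e^{tw(v)}$ by $e^{t(w(v)+p)}\psi_v(-k,r)$. For $v=e^{\xi/\sigma}$ with $\xi$ bounded, \eqref{eq:local} and the differential equation in \eqref{eq:kappa} show that the logarithm of this factor is
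\[
 \frac tL\bigl(\sigma\xi-\sigma\kappa'(\xi)+(q-p)\kappa(\xi)\bigr)+o(1)=\frac t{t_*}\int_0^\xi\kappa'(u)^2\,\rd u+o(1)=\frac{\tau\xi^3}3+o(1).
\]
Together with Lemma~\ref{lm:Xconv} and $D=\sigma\kappa'$, this shows that each term whose roots have bounded $s_v$ converges to the corresponding term of \eqref{eq:Dlim}. By \eqref{eq:term} with a fixed $Q$, the terms containing a root with $|s_v|>R$ contribute $O(e^{-R^2/2})$. So the series converges for each $z$ and is bounded uniformly in $z$. As $\sigma\pi_1\to1/\sqrt{2\pi}$, the limit follows.

Nonnegativity is now clear. Continuity follows by a diagonal argument, because the limit holds along every approximating sequence.
\end{proof}

\section{A uniform upper bound for the transition probabilities}\label{sec:uniform}

A jump $h\to h'$ corresponds to a jump $\check h'\to\check h$, and $h$ and $\check h$ have the same number of possible jumps. Hence
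\begin{equation}\label{eq:dual}
 P_t(h,g)=P_t(\check g,\check h),\qquad\text{and also}\qquad \beta_t(h,g)=\beta_t(\check g,\check h).
\end{equation}
In particular, $P_t$ is doubly stochastic. For a nonnegative kernel $K$ on $\HH$ with $K(h+1,g+1)=K(h,g)$, define
\[
 \|K\|:=\binom LN\sup_{h,g}\max\Bigl(\sigma K(h,g),\sum_{k\in\Z}K(h,g+k)\Bigr),\qquad U(\tau):=\|P_{\tau t_*}\|.
\]
Then $\|KP_t\|\le\|K\|$, and $\|K'K\|\le\varepsilon\|K\|$ if the row sums of $K'$ are at most $\varepsilon$. So $U$ is nonincreasing.

\begin{prop}\label{prop:U}
For every $\tau>0$ we have $\limsup_{\sigma\to\infty}U(\tau)<\infty$.
\end{prop}

The proof needs a rough bound to start the induction, and a lower tail estimate.

\subsection{A rough bound}

The trivial bound $U\le\sigma\binom LN$ is too weak when $L$ is very large compared with $N$. We replace it using Nash's argument.

\begin{lm}\label{lm:Nash}
For $0<\tau\le1$ we have $U(\tau)\le(CN/\tau)^{CN}$.
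\end{lm}

\begin{proof}
The symmetric part $\mathcal S$ of the generator on the ring generates the symmetric exclusion process. By Liggett's comparison inequality \cite[Proposition~VIII.1.7]{Lig}, the probability that all its particles lie in a given set at time $s$ is at most the same probability for independent walks. So for $0<s\le L^2$, the entries of $e^{s\mathcal S}$ are at most $a(s):=(CN/\sqrt s)^N$.

Let $f$ be a row of $\bar P_t$, and let $y(t):=\langle f,f\rangle$, with respect to counting measure. By the spectral theorem,
\[
 y'(t)=2\langle f,\mathcal Sf\rangle\le\frac2s\langle f,(e^{s\mathcal S}-1)f\rangle\le\frac2s\bigl(a(s)-y(t)\bigr).
\]
Thus $Y(s):=y(4Ns/3)$ satisfies $Y(s)\le a(s)+e^{-2N}Y(s/4)$. Since $a(s/4)=2^Na(s)$ and $Y\le1$, iteration gives $Y(s)\le2a(s)$. By \eqref{eq:dual} the same holds for columns, and the Cauchy--Schwarz inequality gives $\bar P_{3Ns}\le2a(s)$. Take $s=\tau L^2/(3N\sigma)$, and use $\binom LN\le L^N$ and $\sigma^2\le N$.
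\end{proof}

\subsection{A lower tail estimate}

Place independent mean-one exponential weights on $\Z^2$. Let $G(a,b)$ be the largest weight of an up-right path from $(1,1)$ to $(a,b)$, and put $\mu(a,b):=(\sqrt a+\sqrt b)^2$ and $n:=\min(a,b)$. By~\cite{Joh}, $G(a,b)$ is distributed as the largest eigenvalue of the Laguerre unitary ensemble. Theorem~2 of Ledoux and Rider~\cite{LR} therefore gives, for all $a,b\ge1$ and $0<u\le1$,
\begin{equation}\label{eq:LR}
 \prob\bigl(G(a,b)\le\mu(a,b)-u\sqrt{ab}\bigr)\le Ce^{-cn^2u^3},\qquad \prob\bigl(G(a,b)\ge\mu(a,b)+u\sqrt{ab}\bigr)\le Ce^{-cnu^{3/2}}.
\end{equation}
Let $G^\vartheta(a,b)$ be the maximum over the paths that stay in the strip $\{(i,j):|i/a-j/b|\le\vartheta\}$. Lower tail bounds for such constrained passage times appear in~\cite{GH}. We need one that is uniform in $a/b$.

\begin{lm}\label{lm:strip}
For $0<\vartheta\le1$ we have $\prob\bigl(G^\vartheta(a,b)\le\mu(a,b)-\vartheta^2\sqrt{ab}\bigr)\le Ce^{-cn^2\vartheta^6}$.
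\end{lm}

\begin{proof}
We may assume that $n\vartheta^3$ exceeds a large constant. Put $d:=\vartheta^2\sqrt{ab}/100$. The function
\[
 \ell(i,j):=\mu(i,j)+\sqrt{ab}\,\bigl(\sqrt{i/a}-\sqrt{j/b}\bigr)^2
\]
is linear. Let $V_\pm$ be the set of lattice points of $[1,a]\times[1,b]$ with $|i/a-j/b\mp\vartheta|\le2/n$. We claim that
\begin{equation}\label{eq:Ott}
 \prob\bigl(G(v)>\ell(v)-d\text{ for some }v\in V_\pm\bigr)\le1/8 .
\end{equation}
We argue as in Ottaviani's inequality. The point $v^*:=(2a\pm\lfloor\vartheta a\rfloor,2b)$ satisfies $\ell(v^*)\ge\mu(v^*)+8d$. For $v\in V_\pm$, the point $(i',j'):=v^*-v$ has $1\le j'/b\le2$ and $|i'/a-j'/b|\le3/n$, so $\mu(i',j')\ge\ell(i',j')-d$. By \eqref{eq:LR}, the passage time from $v+(1,1)$ to $v^*$ is at least $\ell(v^*-v)-2d$ with probability at least $1/2$. This passage time is independent of the event that $v$ is the lexicographically first point of $V_\pm$ with $G(v)>\ell(v)-d$. Hence the probability in \eqref{eq:Ott} is at most $2\prob(G(v^*)\ge\mu(v^*)+5d)\le Ce^{-cn\vartheta^3}$, which proves the claim.

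A path that leaves the strip visits a point $v$ such that both $v$ and $v':=(a+1,b+1)-v$ lie in $V_+\cup V_-$. Apply \eqref{eq:Ott} to the weights and to their rotation by $180$ degrees. With probability at least $1/2$, every such path has weight at most
\[
 \ell(v)+\ell(v')-2d\le\mu(a,b)+4\sqrt{ab}/n-2d\le\mu(a,b)-d .
\]
The event that all paths leaving the strip have weight at most $\mu(a,b)-d$ is decreasing in the weights, and so is the same event for paths in the strip. By Harris's inequality,
\[
 \tfrac12\,\prob\bigl(G^\vartheta(a,b)\le\mu(a,b)-d\bigr)\le\prob\bigl(G(a,b)\le\mu(a,b)-d\bigr),
\]
and \eqref{eq:LR} completes the proof.
\end{proof}

\begin{lm}\label{lm:tail}
Let $0<\delta\le1$, $\delta\sigma\ge90$ and $t=\delta t_*$. For all $h_0\in\HH$ and $x\in\Z$,
\[
 \prob\Bigl(\frac{h_t(x)-px+pqt}\sigma<\max[h_0]_0-\frac5\delta\Bigr)\le Ce^{-c\delta^{-4}}.
\]
\end{lm}

\begin{proof}
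Choose a maximizer $x_0\in\Z$ of $h_0(x')-px'$ such that $x-x_0=(q-p)t+\gamma L$ with $|\gamma|\le1$. Choose $y\in(5\sigma/\delta-1,5\sigma/\delta]$ so that
\[
 a:=p^2t-\gamma N+y,\qquad b:=a+x-x_0=q^2t+\gamma(L-N)+y
\]
are integers. The event in the lemma implies $h_t(x)<h_0(x_0)-a$.

For $i,j\ge0$, let $\mathcal G(i,j)>0$ be the time at which the height at $x_0+j-i$ drops below $h_0(x_0)-i$. For $i,j\ge1$, it exceeds $\max(\mathcal G(i-1,j),\mathcal G(i,j-1))$ by a mean-one exponential weight. These weights coincide at points that differ by a multiple of $(-N,L-N)$, and are otherwise independent. We must bound $\prob(\mathcal G(a,b)\le t)$.

We have $pqt=\delta\sigma L$ and $0\le y\le\sigma^2\le\min(N,L-N)$. Hence
\[
 \Bigl|\frac a{p^2t}-1\Bigr|+\Bigl|\frac b{q^2t}-1\Bigr|\le\frac2{\delta\sigma}.
\]
Take $\vartheta:=1/(5\delta\sigma)$. Then $N/a+(L-N)/b\ge1/(2\delta\sigma)>2\vartheta$, so the weights in the strip are independent, and $\mathcal G(a,b)$ stochastically dominates $G^\vartheta(a,b)$. Moreover,
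\[
 \mu(a,b)=\frac ap+\frac bq-pqt\Bigl(\sqrt{\frac a{p^2t}}-\sqrt{\frac b{q^2t}}\Bigr)^2\ge t+\frac{yL}{\sigma^2}-\frac{4L}{\delta\sigma}\ge t+\frac L{2\delta\sigma}\ge t+\vartheta^2\sqrt{ab}.
\]
Finally, $\min(a,b)\ge\delta\sigma^3/2$, so $\min(a,b)\vartheta^3\ge c\delta^{-2}$. Now apply Lemma~\ref{lm:strip}.
\end{proof}

\subsection{Induction on time scales}

The exponent $\delta^{-4}$ in Lemma~\ref{lm:tail} matches the exponent in Proposition~\ref{prop:crude}. So a bounded number of consecutive bad time steps is unlikely enough to pay for the bound on the next smaller scale.

\begin{proof}[Proof of Proposition~\ref{prop:U}]
The map $h\mapsto(x\mapsto h(-x)+x)$ exchanges particles and holes and preserves $U$. So we may assume $p\le1/2$. Let $\sigma^{-3/4}\le\delta\le\delta_0$, where $\delta_0$ is a small absolute constant and $\sigma$ is large. Put $t=\delta t_*$ and $P:=P_t$.

Let $\mathcal M$ be the set of multiples of $\lceil\delta^4L\rceil$ in $[0,L)$. It has at most $2\delta^{-4}$ points. Call $g\in\HH$ \emph{rough} if
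\[
 \min_{x\in\Z}(g(x)-px)<\min_{x\in\mathcal M}(g(x)-px)-\sigma/\delta .
\]
For $\lambda\ge0$ we have $\E\,e^{\lambda(p-S_1)}\le e^{p\lambda^2/2}$. The density bound preceding \eqref{eq:bridge} and Doob's inequality give
\begin{equation}\label{eq:rough}
 \unif(\text{rough})\le C\delta^{-4}\,\prob\Bigl(\max_{x\le\delta^4L}(px-S_x)>\frac\sigma\delta\Bigr)\le C\delta^{-4}e^{-q\delta^{-6}/2}\le e^{-\delta^{-5}}.
\end{equation}

Write $P=B+R_1+R_2$ as follows. The kernel $B$ is the restriction of $P$ to the pairs with $\beta_t(h,g)\ge-6/\delta$. The kernel $R_1$ is its restriction to those remaining pairs for which the event of Lemma~\ref{lm:tail} holds at some $x\in\mathcal M$. Then $R_2(h,g)>0$ only if $g$ is rough. By Proposition~\ref{prop:crude} with $Q=6/\delta$, we have $\|B\|\le e^{C_1\delta^{-4}}$. By Lemma~\ref{lm:tail}, the row sums of $R_1$ are at most $e^{-c_1\delta^{-4}}$. Here $C_1\ge1$ and $c_1>0$ are absolute constants.

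Set $m:=\lceil162C_1/c_1\rceil$ and $V(\delta):=U(3m\delta)$, so that $\|P^m\|=V(\delta/3)$. We have
\[
 P^{3m}=P^mR_1^mP^m+\sum_{i=0}^{m-1}P^mR_1^i(B+R_2)P^{2m-1-i}.
\]
The row sums of $P^mR_1^iR_2$ are bounded by the probability of being rough at time $(m+i+1)t$. By \eqref{eq:rough}, this is at most $V(\delta/3)e^{-\delta^{-5}}$. Therefore
\[
 V(\delta)\le e^{-c_1m\delta^{-4}}V(\delta/3)+me^{C_1\delta^{-4}}+me^{-\delta^{-5}}V(\delta/3)^2 .
\]
If $V(\delta/3)\le e^{2C_1(\delta/3)^{-4}}=e^{162C_1\delta^{-4}}$, then for $\delta_0$ small enough,
\[
 V(\delta)\le1+me^{C_1\delta^{-4}}+me^{324C_1\delta^{-4}-\delta^{-5}}\le e^{2C_1\delta^{-4}}.
\]
To start the induction, let $\sigma^{-3/4}/3\le\delta\le\sigma^{-3/4}$. Since $N\le2\sigma^2$, Lemma~\ref{lm:Nash} gives $V(\delta)\le U(\sigma^{-3/4})\le e^{\sigma^3}\le e^{2C_1\delta^{-4}}$ for large $\sigma$. Hence $V(\delta)\le e^{2C_1\delta^{-4}}$ for all $\delta\in[\sigma^{-3/4},\delta_0]$. Since $U$ is nonincreasing, the proposition follows.
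\end{proof}

\section{Proof of Theorem~\ref{thm:main}: The height-function version}\label{sec:pfmain}

Constants in this section may depend on $\tau_\pm$. We first show that, for large $\sigma$ and $t/t_*\in[\tau_-,\tau_+]$,
\begin{equation}\label{eq:exp}
 \sigma\binom LNP_t(h,g)\le Ce^{-c|\beta_t(h,g)|}.
\end{equation}
For $\beta_t(h,g)\ge0$ this is Proposition~\ref{prop:crude}. Suppose that $\beta_t(h,g)=-2R<0$, and put $t':=t/2$.

If $\beta_{t'}(h_0,h_{t'})\le-R$, then either $\max[h_{t'}]_{t'}-\max[h_0]_0\le-R/2$, or the oscillation of $[h_{t'}]_{t'}$ is at least $R/2$. The first event has probability at most $Ce^{-cR}$, by \eqref{eq:mgf} with $z=-1/2$. So does the second, by Proposition~\ref{prop:U} and \eqref{eq:bridge}. Both bounds are uniform in $h_0$.

For every $f\in\HH$ we have $\beta_{t'}(h,f)+\beta_{t'}(f,g)\le\beta_t(h,g)$, so one of the two terms is at most $-R$. Split the sum $P_t(h,g)=\sum_fP_{t'}(h,f)P_{t'}(f,g)$ accordingly. In each part, sum the factor with $\beta_{t'}\le-R$ by the preceding paragraph, using \eqref{eq:dual} if it is the second factor, and bound the other factor by Proposition~\ref{prop:U}. This proves \eqref{eq:exp}.

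By Proposition~\ref{prop:conv}, the bound \eqref{eq:exp} passes to $\cP_\tau$. After halving $c$, it remains to prove \eqref{eq:main} when $\beta_t(h,g)$ is bounded. Both $P_t$ and $\cP_\tau$ are invariant under a common vertical shift of their arguments, so we may assume that $\max[h]_{t_0}\in[0,1]$. Then $(\tau,[h]_{t_0},[g]_{t_0+t})$ lies in a fixed compact subset of $(0,\infty)\times\uc\times\lc$. Along any convergent subsequence, Proposition~\ref{prop:conv} shows that $\sigma\binom LNP_t(h,g)$ and $\cP_\tau([h]_{t_0},[g]_{t_0+t})$ have the same limit. This gives the uniform convergence. \qed

\section{Proof of Theorem~\ref{thm:ring} and Corollary~\ref{cor:profile}: The ring}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
The function $\cK_\tau(\h,\g)$ does not change when a constant is added to $\h$ or to $\g$. By Theorem~\ref{thm:main}, it is jointly continuous, and we may regard it as a function on the compact set $\{\max\h=0\}\times\{\min\g=0\}$. Summing \eqref{eq:main} over the vertical shifts of $g$ produces a Riemann sum. Hence
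\begin{equation}\label{eq:ringadd}
 \binom LN\bar P_t(h,g)=\cK_\tau([h]_{t_0},[g]_{t_0+t})+o(1),
\end{equation}
uniformly in $h$, $g$, $t_0$, and $\tau$ in compact subsets of $(0,\infty)$. The matrices $\bar P_t$ form a doubly stochastic semigroup. By \eqref{eq:ringadd} and the invariance principle for $\unif$,
\begin{equation}\label{eq:CK}
 \E\,\cK_\tau(\h,\bb)=\E\,\cK_\tau(\bb,\g)=1,\qquad \cK_{\tau+\tau'}(\h,\g)=\E\bigl[\cK_\tau(\h,\bb)\cK_{\tau'}(\bb,\g)\bigr].
\end{equation}

\emph{Large times.} Let $\mathbf Kf(\h):=\E[\cK_1(\h,\bb)f(\bb)]$. This is a compact contraction on the real mean-zero functions in $L^2$ of the bridge law. Suppose that its norm is $1$. Then the norm is attained at some $f\ne0$. Equality in Jensen's inequality shows that, for almost every $\h$, the function $f$ is almost surely constant under the law with density $\cK_1(\h,\cdot)$. So $\mathbf K\mathbf 1_{f>0}$ takes the values $0$ and $1$ almost surely. It is continuous on the connected space $\{\h\in C(\R/\Z):\h(0)=0\}$, on which the bridge has full support. Hence it is identically $0$ or identically $1$. This is impossible, since its mean is $\prob(f(\bb)>0)\in(0,1)$.

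Thus the norm is less than $1$, and \eqref{eq:CK} gives $\sup|\cK_{\tau_1}-1|\le1/4$ for some $\tau_1$. By \eqref{eq:ringadd}, $\sup|\binom LN\bar P_{\tau_1t_*}-1|\le1/2$ for large $\sigma$. As functions of time, both suprema are nonincreasing and submultiplicative. So both are at most $Ce^{-c\tau}$ for $\tau\ge\tau_-$, and \eqref{eq:ringadd} is uniform in $\tau\ge\tau_-$.

\emph{Positivity.} Fix $\h$ and $\g$. Since $\cK_{\tau_1}>0$, there is a $\beta$ for which the analytic function $\tau\mapsto\cP_\tau(\h,\g+\beta)$ is not identically zero. As $\cP_\tau$ is continuous and nonnegative, $\cK_\tau(\h,\g)>0$ for all but countably many $\tau$. This holds for every pair $(\h,\g)$. By \eqref{eq:CK} and Fubini's theorem, for every $\tau>0$,
\[
 \cK_\tau(\h,\g)=\frac1\tau\,\E\int_0^\tau\cK_u(\h,\bb)\cK_{\tau-u}(\bb,\g)\,\rd u>0 .
\]
By compactness, $\cK_{\tau_-}\ge c$, and by \eqref{eq:CK} the same bound holds for $\tau\ge\tau_-$. So the error in \eqref{eq:ringadd} is also a relative error.
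\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:profile}]
Let $r<\infty$. If $[h]_0-\max[h]_0\to\h$ in $\uc$, then by \eqref{eq:ringadd} and the invariance principle, the $L^r$ norm on the left converges to $\|\cK_\tau(\h,\bb)-1\|_{L^r}$. Every sequence of initial conditions has such a subsequence, and every $\h$ with $\max\h=0$ arises as a limit. So the maxima converge.

In the same way, the largest and smallest entries of $\binom LN\bar P_{\tau t_*}$ converge to $\max\cK_\tau$ and $\min\cK_\tau$. This gives the separation profile. It also gives the case $r=\infty$, because continuous functions are dense in $\lc$ and the bridge has full support.
\end{proof}

\section{Proof of Theorems~\ref{thm:PKPZ} and~\ref{thm:small}: The periodic KPZ fixed point}\label{sec:pfPKPZ}

\begin{proof}[Proof of Theorem~\ref{thm:PKPZ}]
Let $F$ be bounded and continuous on $C(\R/\Z)$, let $t=\tau t_*$, and suppose that $\sigma\to\infty$ and $[h]_{t_0}\to\h$ in $\uc$. Apply \eqref{eq:main}, and sum first over the vertical shifts of $g$ and then over the configurations on the ring. The first sum is a Riemann sum, and the invariance principle applies to the second. We obtain
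\[
 \sum_gP_t(h,g)F([g]_{t_0+t})\longrightarrow\int F(\g)\cP_\tau(\h,\g)\,\nu(\rd\g).
\]
This holds along every sequence converging to $\h$, and uniform convergence implies convergence in $\uc$. By the Markov property and induction on $m$, the vector in (b) converges in law to a vector with the density in (a). The limit does not depend on the sequence $(N,L)$. Taking $L=2N$ and applying \cite[Theorem~1.4]{BLL} identifies its finite-dimensional distributions with those of $\cH$. This proves (a) and (b).

The oscillation of $h(x)-px$ is at most $qN=\sigma^2$, so that of $[h]_t$ is at most $\sigma$. On the other hand, $\cH(\frac12,\tau;\h)-\cH(0,\tau;\h)$ is an unbounded random variable, by (a) and the positivity of $\cK_\tau$. This proves (c).
\end{proof}

The particle-position version \cite[Theorem~1.3]{BLL} extends in the same way. Indeed, for $k=p^2t-\alpha N+O(1)$, with positions interpolated linearly in the label, the rescaled position $Y=p(\alpha L+(q-p)t-y_{-k}(t))/\sigma$ satisfies $Y=[h_t]_t(\alpha-Y\sigma/N)+O(1/\sigma)$, and $\sigma/N\le1/\sigma$.

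\begin{proof}[Proof of Theorem~\ref{thm:small}]
Put $M(\tau):=\max\cH(\cdot,\tau;\h)$ and $M(0):=\max\h$. Let $\sigma\to\infty$ in \eqref{eq:mgf} with $|z|\le1/4$. The cases $z=\pm1/2$ provide uniform integrability, so
\[
 \log\E\,e^{-A_1(z)(M(\tau)-M(0))}=\tau A_2(z)+O(|z|),
\]
uniformly in $\tau$ and $\h$. The leading term is the parametric formula of Derrida and Lebowitz~\cite{DL}. In the variable $\gamma=-A_1(z)$, we have $A_2(z)=-\gamma+\frac{\sqrt\pi}4\gamma^2+O(|\gamma|^3)$ near $0$.

Let $0=\tau_0<\dots<\tau_m$ and $\theta_1,\dots,\theta_m\in\R$. Apply this estimate with $\gamma=\theta_i/\sqrt\lambda$ on each time interval, using the Markov property from Theorem~\ref{thm:PKPZ}(a). With $\Delta_i:=M(\lambda\tau_i)-M(\lambda\tau_{i-1})+\lambda(\tau_i-\tau_{i-1})$, we get
\[
 \log\E\exp\Bigl(\sum_{i=1}^m\frac{\theta_i\Delta_i}{\sqrt\lambda}\Bigr)=\frac{\sqrt\pi}4\sum_{i=1}^m\theta_i^2(\tau_i-\tau_{i-1})+O(\lambda^{-1/2}),
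\]
uniformly in $\h$. So the variables $\Delta_i/\sqrt\lambda$ converge to independent centered Gaussians with variances $\frac{\sqrt\pi}2(\tau_i-\tau_{i-1})$. Since $\cK_\tau\le C$ for $\tau\ge1$, the oscillation of $\cH(\cdot,\lambda\tau_i;\h)$ is tight, uniformly in $\h$ and large $\lambda$. It vanishes after division by $\sqrt\lambda$, and the theorem follows.
\end{proof}

\end{document}
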